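\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{hyperref}
\newcommand{\bF}{\mathbb F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ft}{\mathfrak t}
\newcommand{\HH}{H\!H}
\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Tr}{\mathrm{Tr}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\le}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\ge}{\geqslant}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{conj}[equation]{Conjecture}

\theoremstyle{definition}
\newtheorem{eg}[equation]{Example}

\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\title{On the strong regularity conjecture for the cohomology of finite
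groups and blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the local cohomology $H^{i,-i}_\fm H^*(G,k)$ for every finite
group $G$ and every $i$. This settles Benson's strong regularity
conjecture. It is false at every prime, the smallest counterexample has
order $256$, and a condition on elementary abelian subgroups tells exactly
which groups satisfy it. We obtain corresponding formulas for the
cohomology of fusion systems and the Hochschild cohomology of blocks.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group and $k$ a field of characteristic $p>0$. The
Hochschild cohomology $\HH^*(kG)$ is a direct sum of the cohomology rings
$H^*(C_G(g),k)$. Benson, Kessar and Linckelmann~\cite{BKL} show that the
BV operator is a derivation on each of these rings, so that it can be
computed from their generators. The degrees in which generators and
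relations occur are controlled by the local cohomology
$H^{i,j}_\fm H^*(G,k)$. Here $\fm$ is the ideal of elements of positive
degree, $i$ is the cohomological degree, and $j$ is the internal degree.

Benson~\cite{Benson:2004} made two conjectures about these groups. The
regularity conjecture, which amounts to their vanishing for $i+j>0$, was
proved by Symonds~\cite{Symonds}. It was extended to fusion systems and to
the Hochschild cohomology of blocks by Kessar and Linckelmann~\cite{KL}.
The second conjecture also covers the line $i+j=0$.

\begin{conj}[Strong regularity conjecture]\label{conj}
If $G$ has $p$-rank $r$, then $H^{i,j}_\fm H^*(G,k)=0$ whenever $i<r$ and
$i+j\ge 0$.
\end{conj}

In the terminology of \cite{Benson:2004,GK}, this says that every filter
regular system of parameters is very strongly quasi-regular. It is known
when the depth of $H^*(G,k)$ is at least $r-2$ \cite{Benson:2004}. Green
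and King~\cite{GK} verified it for all groups of order less than $256$,
by computing the cohomology of the $2328$ groups of order $128$.

We compute the whole of the line $i+j=0$. Call two elementary abelian
$p$-subgroups of rank $i$ \emph{adjacent} if their intersection has rank
$i-1$. A \emph{component of rank $i$} is a connected component of the
resulting graph. A component is \emph{closed} if each of its members is
maximal among the elementary abelian $p$-subgroups of $G$. Thus every
component of rank $r$ is closed. If $V$ is elementary abelian of rank $i$,
then $H^{i,-i}_\fm H^*(V,k)$ has a canonical generator, and we write $t_V$
for its transfer to $G$.

\begin{theorem}\label{th:main}
Let $G$ be a finite group and $i\ge 0$. Let $V$ and $V'$ range over the
elementary abelian $p$-subgroups of $G$ of rank $i$.
\begin{enumerate}
\item[\rm (i)] If $V$ is not maximal then $t_V=0$. If $V$ and $V'$ are
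conjugate or adjacent then $t_V=t_{V'}$.
\item[\rm (ii)] If one $V$ is chosen from each conjugacy class of closed
components, then the corresponding elements $t_V$ are linearly independent.
\item[\rm (iii)] The elements $t_V$ span $H^{i,-i}_\fm H^*(G,k)$.
\end{enumerate}
Hence the dimension of $H^{i,-i}_\fm H^*(G,k)$ is the number of conjugacy
classes of closed components of rank $i$. In particular, $G$ satisfies
Conjecture~\ref{conj} if and only if all its closed components have rank
equal to the $p$-rank of $G$.
\end{theorem}

Statement (i) is Proposition~\ref{pr:relations}, statement (ii) is
Proposition~\ref{pr:independent}, and statement (iii) is
Proposition~\ref{pr:span}. The last sentence follows from these and
Symonds' theorem. Closed components of smaller rank do exist, and in
Section~\ref{se:examples} we deduce the following from statement (ii).

\begin{theorem}\label{th:false}
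Conjecture~\ref{conj} is false for every prime $p$. It fails for
\begin{enumerate}
\item[\rm (i)] a group of order $p^8$, nilpotency class two and $p$-rank six;
\item[\rm (ii)] a group of order $p^7$ and $p$-rank five, if $p$ is odd;
\item[\rm (iii)] the simple groups $PSL_m(p^f)$ with $m\ge 6$, or with
$m\ge 4$ and $f\ge 2$.
\end{enumerate}
\end{theorem}

By the result of Green and King, the example in (i) with $p=2$ has the
least possible order. In the other direction, Section~\ref{se:positive}
contains the proof of the next theorem. The example in (ii) shows that its
bounds are sharp for odd $p$.

\begin{theorem}\label{th:true}
If $G$ has $p$-rank $r$, then $H^{i,-i}_\fm H^*(G,k)=0$ whenever $i<r$ and
$i\le 3$. Conjecture~\ref{conj} holds for all groups of $p$-rank at most
four, and for all symmetric groups.
\end{theorem}

Theorem~\ref{th:main} has analogues for the two cohomology rings attached
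to a block. Theorem~\ref{th:fusion} treats the cohomology of a saturated
fusion system. Theorem~\ref{th:HH} treats Hochschild cohomology, and gives
a $p$-local formula for the derived invariants $\dim H^{i,-i}_\fm\HH^*(B)$
of a block $B$.

The proof of Theorem~\ref{th:main}\,(iii) refines Symonds'
argument~\cite{Symonds}, which rests on work of Quillen~\cite{Quillen} and
Duflot~\cite{Duflot}. Cameron~\cite{Cameron} has also studied local
cohomology by means of Duflot's filtration. The proof of (ii) combines the
spectral sequence of Greenlees~\cite{Greenlees} with an induction argument
in the style of Dress~\cite{Dress}. Our graph is analogous to the one which
Hochster and Huneke~\cite{HH} use to describe the top local cohomology of
an equidimensional ring. Here it also governs local cohomology below the
Krull dimension. A different conjecture in this area, Carlson's conjecture
on depth, was recently disproved in~\cite{Dai}.

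\section{Local cohomology and the classes $t_V$}

Local cohomology commutes with extension of the ground field, so we assume
that $k$ is algebraically closed. We write $H^*(K)$ for $H^*(K,k)$. For $p$
odd, dimensions and varieties refer to the subring of elements of even
degree. For a finitely generated graded $H^*(G)$-module $M$ and a subgroup
$K$ of $G$, set
\[ T_i(M)=H^{i,-i}_\fm(M),\qquad T_i(K)=T_i(H^*(K)). \]
Local cohomology does not depend on the choice of a graded ring over which
the module is finitely generated, so $T_i(K)$ depends only on $K$. We have
$H^s_\fm(M)=0$ for $s>\dim M$. Hence $T_i$ is right exact on modules of
dimension at most $i$.

We identify $H^*(K)$ with $H^*(G,k[G/K])$. For $K\le K'$, the projection
$G/K\to G/K'$ induces the transfer $\Tr_K^{K'}$. This is $H^*(G)$-linear,
and so acts on local cohomology. If $W$ is a proper subgroup of an
elementary abelian group $V$, then $\Res^V_W$ is surjective and
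$\Tr_W^V\Res^V_W=0$, so that
\begin{equation}\label{eq:zero}
\Tr_W^V=0.
\end{equation}

Let $V$ be elementary abelian of rank $i$, let $x_1,\dots,x_i$ be a basis
of $\Hom(V,\bF_p)$, and let $y_j$ be the Bockstein of $x_j$. The local
cohomology of $H^*(V)$ is concentrated in cohomological degree $i$ and
internal degrees at most $-i$. The space $T_i(V)$ is one dimensional,
spanned by
\[ [V]=\frac{x_1\cdots x_i}{y_1\cdots y_i}. \]
For $p=2$ this is $1/(x_1\cdots x_i)$. For $p$ odd, a change of basis
multiplies numerator and denominator by the same determinant, and for $p=2$
this determinant is one. So $[V]$ does not depend on the basis, and is
preserved by isomorphisms. For $V\le G$ we set
\[ t_V=\Tr_V^G[V]\in T_i(G). \]
A \emph{hyperplane} of $V$ is a subgroup of index $p$.

\begin{lemma}\label{le:closed}
Let $W$ be a hyperplane of a member $V$ of a closed component. Then every
elementary abelian subgroup $E$ of $G$ properly containing $W$ belongs to
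this component.
\end{lemma}

\begin{proof}
Choose $V'\le E$ containing $W$ with index $p$. Then $V'$ is equal or
adjacent to $V$. So it lies in the component and is maximal, whence $E=V'$.
\end{proof}

We use two published results. The first is Quillen's stratification
theorem~\cite{Quillen}. The variety of $H^*(E)$, for $E$ elementary
abelian, is $E_k=k\otimes_{\bF_p}E$. Call $\alpha\in E_k$ \emph{generic} if
it does not lie in $E'_k$ for any proper subgroup $E'$ of $E$. Then the
points of the variety of $H^*(G)$ correspond bijectively to the conjugacy
classes of pairs $(E,\alpha)$ with $E\le G$ elementary abelian and
$\alpha\in E_k$ generic. In particular, the dimension of $H^*(G)$ is the
$p$-rank of $G$.

The second is the spectral sequence of Greenlees~\cite{Greenlees},
\begin{equation}\label{eq:Greenlees}
E_2^{s,t}=H^{s,t}_\fm H^*(G,M)\Longrightarrow H_{-s-t}(G,M),
\end{equation}
which is natural in the $kG$-module $M$. Its differential $d_n$ raises $s$
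by $n$.

\begin{lemma}\label{le:edge}
For the subgroups $K\le G$ of $p$-rank at most $i$, there are linear maps
$e_K\colon T_i(K)\to k$ which are compatible with conjugation and transfer.
If $V$ is elementary abelian of rank $i$, then $e_V[V]\ne 0$.
\end{lemma}

\begin{proof}
Take $M=k[G/K]$ in \eqref{eq:Greenlees}. The columns with $s>i$ vanish, so
there is an edge map $e_K\colon E_2^{i,-i}\to H_0(G,k[G/K])=k$. A map
$G/K\to G/K'$ of $G$-sets induces the identity on this copy of $k$, which
gives the compatibility. For $K=V$ only the column $s=i$ is non-zero, and
so $e_V$ is an isomorphism.
\end{proof}

\section{Relations between the classes $t_V$}

Let $W$ be a hyperplane in an elementary abelian group $V$ of rank $i$, and
let $\Omega$ be the kernel of the augmentation $k[V/W]\to k$. By
\eqref{eq:zero}, the long exact cohomology sequence breaks up to give
\begin{equation}\label{eq:ses}
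0\to H^*(V)\to H^{*+1}(V,\Omega)\to H^{*+1}(W)\to 0.
\end{equation}

\begin{lemma}\label{le:connecting}
The connecting map $T_{i-1}(W)\to T_i(V)$ of \eqref{eq:ses} is an
isomorphism.
\end{lemma}

\begin{proof}
Write $V=W\times C$, so that
$H^*(V,\Omega)=H^*(W)\otimes H^*(C,\Omega)$. Since $\Omega$ has no free
$kC$-summand, $H^*(C,\Omega)$ agrees with Tate cohomology in all
non-negative degrees. Thus the periodicity generator in $H^2(C)$ acts
injectively on it. It follows that $H^*(V,\Omega)$ has depth $i$, and so
$H^{i-1}_\fm H^*(V,\Omega)=0$. The connecting map is therefore an injection
between one dimensional spaces.
\end{proof}

The following is statement (i) of Theorem~\ref{th:main}.

\begin{prop}\label{pr:relations}
If $V$ is not maximal then $t_V=0$. If $V$ and $V'$ are conjugate or
adjacent then $t_V=t_{V'}$.
\end{prop}

\begin{proof}
The first statement follows from \eqref{eq:zero} and transitivity of
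transfer. The statement about conjugates holds because isomorphisms
preserve $[V]$.

Suppose that $V$ and $V'$ are adjacent, and set $W=V\cap V'$. Let $D$ be
the complex
\[ k[G/W]\to k[G/V]\oplus k[G/V'],\qquad gW\mapsto(gV,-gV'), \]
in cohomological degrees $-1$ and $0$. By \eqref{eq:zero}, its
hypercohomology lies in an exact sequence of $H^*(G)$-modules
\[ 0\to H^*(V)\oplus H^*(V')\to H^*(G,D)\to H^{*+1}(W)\to 0. \]
Up to a common sign, its pushouts along the two projections are the
extension \eqref{eq:ses} for $V$ and the negative of that for $V'$. There
is an isomorphism $V\to V'$ which is the identity on $W$. So by
Lemma~\ref{le:connecting}, the connecting map sends $[W]$ to
$\lambda([V],-[V'])$ for some $\lambda\ne0$. Hence $([V],-[V'])$ maps to
zero in $T_i(H^*(G,D))$.

The sum of the two augmentations is a map of complexes $D\to k$. The
induced map $H^*(G,D)\to H^*(G)$ restricts to the transfers on $H^*(V)$ and
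$H^*(V')$. Applying it gives $t_V-t_{V'}=0$.
\end{proof}

\section{Closed components}

In this section we attach a linear form on $T_i(G)$ to each conjugacy class
of closed components of rank $i$. If $i$ is less than the $p$-rank of $G$,
there is no edge map for $G$ itself. But the centralisers of the
hyperplanes in a closed component have $p$-rank $i$, and we shall glue
their edge maps together. We begin with a known property of the transfer
(see Benson~\cite{Benson:1993}), whose short proof we include.

\begin{lemma}\label{le:transfer}
Let $E\le G$ be elementary abelian, let $\alpha\in E_k$ be generic, and set
$C=C_G(E)$. Then some element in the image of $\Tr_C^G$ is non-zero at the
point $(E,\alpha)$ of the variety of $H^*(G)$.
\end{lemma}

\begin{proof}
By the Mackey formula and \eqref{eq:zero}, the value of $\Tr_C^G(u)$ at
$(E,\alpha)$ is the sum of the values of $u$ at the points
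$(E^g,\alpha^g)$, where $gC$ runs over the cosets with $E^g\le C$. Suppose
that such a pair is $C$-conjugate to $(E,\alpha)$. Then it is equal to
$(E,\alpha)$, so $g$ normalises $E$ and $\alpha\in C_E(g)_k$. As $\alpha$
is generic, we get $g\in C$. Thus by Quillen's theorem for $C$, the cosets
other than $C$ give points different from $(E,\alpha)$. Choose $u$, not
necessarily homogeneous, with value one at $(E,\alpha)$ and zero at these
finitely many other points.
\end{proof}

The next result implies statement (ii) of Theorem~\ref{th:main}.

\begin{prop}\label{pr:independent}
Let $\cC$ be the union of the conjugates of a closed component of rank $i$.
There is a linear form $f$ on $T_i(G)$ such that, for $V$ of rank $i$, we
have $f(t_V)\ne0$ if and only if $V\in\cC$.
\end{prop}

\begin{proof}
If $i=0$ then $p\nmid|G|$ and $t_1=|G|$ spans $T_0(G)=k$. So suppose that
$i\ge1$. Let $\cK$ be the set of subgroups of $G$ which centralise a
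hyperplane of some member of $\cC$. It contains $\cC$, and is closed under
conjugation and taking subgroups. By Lemma~\ref{le:closed}, every
elementary abelian subgroup in $\cK$ is contained in a member of $\cC$. In
particular, the groups in $\cK$ have $p$-rank at most $i$.

Let $I\subseteq H^*(G)$ be the intersection of the kernels of the
restrictions to the groups in $\cK$, and set $\bar H=H^*(G)/I$. Let
$\ft\subseteq H^*(G)$ be the ideal spanned by the transfers from the groups
in $\cK$. We claim that
\begin{equation}\label{eq:dim}
\dim\bar H/\ft\bar H\le i-2,
\end{equation}
where for $i=1$ this means that the quotient is zero. Indeed, a point of
the variety of $\bar H$ has the form $(E,\alpha)$, with $E$ contained in a
member of $\cC$. If $E$ has rank $i$ or $i-1$ then $C_G(E)\in\cK$, and by
Lemma~\ref{le:transfer} the ideal $\ft$ does not vanish at this point. The
remaining points form a set of dimension at most $i-2$.

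Let $N$ be the quotient of $\bigoplus_{K\in\cK}H^*(K)$ in which
$u\in H^*(K)$ is identified with its conjugates, and with $\Tr_K^{K'}(u)$
whenever $K\le K'\in\cK$. Write $\langle u\rangle$ for the image of $u$.
Then $N$ is a finitely generated $\bar H$-module, and transfer to $G$
defines a homomorphism
\[ \theta\colon N\to\bar H \]
with cokernel $\bar H/\ft\bar H$. For $K,K'\in\cK$, $u\in H^*(K)$ and
$u'\in H^*(K')$, the Mackey formula and Frobenius reciprocity give
\[ \Tr_{K'}^G(u')\,\langle u\rangle
=\sum_{KgK'}\bigl\langle\Res_{K\cap{}^gK'}({}^gu')\cdot
\Res_{K\cap{}^gK'}(u)\bigr\rangle
=\bigl\langle u'\cdot\Res^G_{K'}\Tr_K^G(u)\bigr\rangle. \]
Suppose that $\sum_K\langle u_K\rangle$ lies in the kernel of $\theta$.
Then $\sum_K\Tr_K^G(u_K)$ restricts to zero on $K'$, so the displayed
identity shows that $\Tr_{K'}^G(u')$ annihilates
$\sum_K\langle u_K\rangle$. Thus $\ft$ annihilates the kernel of $\theta$.
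By \eqref{eq:dim}, both the kernel and the cokernel of $\theta$ have
dimension at most $i-2$. Therefore $\theta$ induces an isomorphism
$T_i(N)\cong T_i(\bar H)$.

By definition, $N$ is the cokernel of a map between direct sums of modules
$H^*(K)$ with $K\in\cK$. These have dimension at most $i$, so $T_i$
preserves this cokernel. Hence the maps $e_K$ of Lemma~\ref{le:edge} define
a linear form $e$ on $T_i(N)$. Let $f$ be the composite
\[ T_i(G)\to T_i(\bar H)\cong T_i(N)\xrightarrow{\ e\ }k. \]
For $V\in\cC$ we have $f(t_V)=e_V[V]\ne0$.

Finally, let $V\notin\cC$ have rank $i$. The image of the transfer
$H^*(V)\to\bar H$ is supported on the intersection of the image of $V_k$
with the variety of $\bar H$. By Quillen's theorem this intersection has
dimension less than $i$. So the map induced on $T_i$ is zero, and
$f(t_V)=0$.
\end{proof}

\section{The Duflot filtration}

We now prove statement (iii) of Theorem~\ref{th:main}. We follow the proof
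of the regularity theorem in \cite{Symonds}, and keep track of the classes
for which the bound is attained. Equivariant cohomology is taken with
coefficients in $k$.

\begin{prop}\label{pr:span}
The space $T_i(G)$ is spanned by the elements $t_V$ with $V$ of rank $i$.
\end{prop}

\begin{proof}
Embed $G$ in a unitary group $U$ of dimension $m$, and let $S$ be the group
of diagonal matrices in $U$ of order dividing $p$. Set $X=U/S$ and
$Y=G\backslash U$. These are closed manifolds of dimension $m$. An
orientation of $U$ orients both, and is preserved by the actions of $G$
and $S$. Set
\[ L=H^*_G(X)\cong H^*_{G\times S}(U)\cong H^*_S(Y). \]
This is the cohomology of the homotopy pullback of $BG\to BU\leftarrow BS$.
All modules in this proof are finitely generated over $H^*(BU)$, and we
compute local cohomology over this ring.

The restriction $L\to H^*(X)$ is surjective \cite[\S6]{Quillen}. So there
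is an element $\xi\in L^m$ whose integral along the fibre is $\pi_!(\xi)=1$.
Multiplication by $\xi$ gives a section of $\pi_!\colon L\to H^{*-m}(G)$,
and hence $\pi_!$ maps $H^{i,m-i}_\fm(L)$ onto $T_i(G)$.

An orbit of $G\times S$ on $U$ determines an orbit $G/V$ in $X$ and an
orbit $S/E$ in $Y$, with $V\cong E$. It has a Gysin map
$\gamma\colon H^*(V)\cong H^*(E)\to L^{*+m}$, which may be computed in
either $X$ or $Y$. The composite $\pi_!\gamma$ is integration over the
finite set $G/V$, which is $\Tr_V^G$. So it suffices to prove that
$H^{i,m-i}_\fm(L)$ is spanned by the elements $\gamma[E]$, for the orbits
$S/E$ in $Y$ with $E$ of rank $i$.

Let $Y_j$ be the closed set of points of $Y$ whose stabiliser in $S$ has
rank at least $j$. Then $Y_j\setminus Y_{j+1}$ is a closed submanifold of
$Y\setminus Y_{j+1}$. By a \emph{stratum of rank $j$} we mean the union $Z$
of an $S$-orbit of its connected components. Let $d=d(Z)$ be the
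codimension of $Z$, let $E$ be the common stabiliser of its points, and
write $S=E\times S'$. Then $S'$ acts freely on $Z$, the quotient $Z/S'$ is
a connected manifold of dimension $m-d$, and
\[ H^*_S(Z)=H^*(E)\otimes H^*(Z/S'). \]
We filter this module by the submodules $H^*(E)\otimes H^{\ge q}(Z/S')$.

The group $E$ has no non-zero fixed vectors in the fibres of the normal
bundle of $Z$. For $p$ odd, this gives the bundle an $S$-invariant complex
structure. So for all $p$ it has an equivariant Thom class. The component
of its Euler class in $H^*(E)\otimes H^0(Z/S')$ is a product of non-zero
linear forms in the polynomial generators of $H^*(E)$. By the filtration,
the Euler class is not a zero divisor. Hence the Gysin sequences break up
into short exact sequences
\[ 0\to\bigoplus_Z H_S^{*-d(Z)}(Z)\to H^*_S(Y\setminus Y_{j+1})
\to H^*_S(Y\setminus Y_j)\to0, \]
where $Z$ runs over the strata of rank $j$. Let $F_j$ be the kernel of
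$L\to H^*_S(Y\setminus Y_j)$. We obtain Duflot's finite
filtration~\cite{Duflot},
\[ L=F_0\supseteq F_1\supseteq\cdots,\qquad
F_j/F_{j+1}\cong\bigoplus_Z H_S^{*-d(Z)}(Z). \]

For $Z$ of rank $j$, the module $H^*_S(Z)$ has a filtration with quotients
$H^*(E)\otimes H^q(Z/S')$, where $0\le q\le m-d$. So its local cohomology
is concentrated in cohomological degree $j$, and
\[ H^{j,m-j}_\fm\bigl(H^{*-d}_S(Z)\bigr)=T_j(E)\otimes H^{m-d}(Z/S'). \]
The top cohomology of a connected manifold is spanned by the class of a
point, which may be zero. Thus the displayed space is spanned by the image
of $[E]$ under the Gysin map of an orbit $S/E\subseteq Z$.

It follows that $H^i_\fm(F_{i+1})=0$ and $H^i_\fm(L/F_i)=0$. So we have an
injection and a surjection
\[ H^{i,m-i}_\fm(F_i/F_{i+1})\hookleftarrow H^{i,m-i}_\fm(F_i)
\twoheadrightarrow H^{i,m-i}_\fm(L). \]
If $E$ has rank $i$, then an orbit $S/E$ lies in $Y_i$, so its Gysin map
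$\gamma$ takes values in $F_i$. We have just seen that the resulting
elements $\gamma[E]$ span the space on the left. Therefore they span the
space in the middle, and hence the space on the right.
\end{proof}

This completes the proof of Theorem~\ref{th:main}.

\begin{remark}
Suppose that $G$ has $p$-rank $r$ and a closed component of rank $i<r$.
Consider \eqref{eq:Greenlees} with $M=k$. By Lemma~\ref{le:edge} we have
$E_\infty^{r,-r}\ne0$, and so $E_\infty^{i,-i}=0$. By Symonds' theorem the
elements of $T_i(G)$ are permanent cycles, so they must be boundaries.
Hence $H^{s,-s-1}_\fm H^*(G)\ne0$ for some $s\le i-2\le r-3$. This recovers
the case of Conjecture~\ref{conj} in which the depth is at least $r-2$.
\end{remark}

\section{Fusion systems and Hochschild cohomology}

Let $\cF$ be a saturated fusion system on a finite $p$-group $P$, and let
$H^*(\cF)\subseteq H^*(P)$ be the ring of stable elements. If $\cF$ is the
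fusion system of a block, this is the block cohomology.

\begin{theorem}\label{th:fusion}
On the elementary abelian subgroups of $P$ of rank $i$, consider the
equivalence relation generated by adjacency and $\cF$-conjugacy. The
dimension of $H^{i,-i}_\fm H^*(\cF)$ is the number of equivalence classes
consisting entirely of maximal elementary abelian subgroups of $P$.
\end{theorem}

\begin{proof}
By \cite[Proposition~5.5]{BLO} there is a $P$-$P$-biset $\Gamma$ with the
following properties. Its orbits have the form $P\times_{(Q,\phi)}P$ with
$\phi\in\Hom_\cF(Q,P)$, it is $\cF$-stable, and $|\Gamma|/|P|\equiv1$
modulo $p$. Composing with the opposite biset, we may suppose that $\Gamma$
is $\cF$-stable on both sides. The operator
\[ \omega=\sum_{(Q,\phi)}\Tr_Q^P\circ\phi^*, \]
with one term for each orbit, is an $H^*(\cF)$-linear projection of
$H^*(P)$ onto $H^*(\cF)$. So $T_i(H^*(\cF))$ is the image of $\omega$ on
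$T_i(P)$.

Let $R$ be the span of the elements $t_V-t_{V'}$, where $V$ and $V'$ are
$\cF$-conjugate. Stability of $\Gamma$ gives $\omega(R)=0$. Now expand
$\omega(t_V)$ by the Mackey formula. Terms which involve restriction to a
proper subgroup of $V$ vanish, since such a subgroup has rank less than
$i$. Each other term is $t_{V'}$ for some $\cF$-conjugate $V'$ of $V$. The
number of these terms is
\[ \sum_{(Q,\phi)}\bigl|(\phi(Q)\backslash P)^V\bigr|\equiv
\sum_{(Q,\phi)}|P:Q|=|\Gamma|/|P|\equiv1\pmod p. \]
So $\omega$ induces the identity on $T_i(P)/R$, and its kernel is exactly
$R$. The result follows from Theorem~\ref{th:main} applied to $P$.
\end{proof}

We turn to Hochschild cohomology. For a $p$-subgroup $V$ of $G$, let
$\Br_V\colon kG\to kC_G(V)$ be the linear map which fixes the elements of
$C_G(V)$ and sends the other group elements to zero. Its restriction to
$(kG)^V$ is the Brauer homomorphism.

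\begin{theorem}\label{th:HH}
Let $B=kGb$ be a block of $kG$. The dual of $H^{i,-i}_\fm\HH^*(B)$ is
isomorphic to the space of families $(z_V)$, indexed by the elementary
abelian $p$-subgroups $V$ of $G$ of rank $i$, with
$z_V\in kC_G(V)\Br_V(b)$, such that
\begin{enumerate}
\item[\rm (i)] $z_{gVg^{-1}}=gz_Vg^{-1}$ for all $g\in G$;
\item[\rm (ii)] $\Br_{V'}(z_V)=\Br_V(z_{V'})$ if $V$ and $V'$ are adjacent;
\item[\rm (iii)] $\Br_E(z_V)=0$ if $E$ is elementary abelian and properly
contains $V$.
\end{enumerate}
In particular, the dimension of this space is invariant under derived
equivalences.
\end{theorem}

\begin{proof}
We have $\HH^*(kG)=H^*(G,kG)$ and $\HH^*(B)=H^*(G,B)$, with $G$ acting by
conjugation. Both are finitely generated over $H^*(G)$. An element
$a\in(kG)^V$ defines a map $k[G/V]\to kG$. Let $t(V,a)\in T_i(\HH^*(kG))$
be the image of $[V]$ under this map. If $a$ is a relative trace from a
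proper subgroup $W$ of $V$, then the map factors through $k[G/W]$, so
$t(V,a)=0$. Thus $t(V,a)=t(V,\Br_V(a))$. For $g\in C_G(V)$, the element
$t(V,g)$ is the class $t_V$ in the summand $T_i(C_G(g))$ of the centraliser
decomposition.

Given a linear form $f$ on $T_i(\HH^*(kG))$, set
\[ z_V=\sum_{g\in C_G(V)}f(t(V,g))\,g^{-1}. \]
By Theorem~\ref{th:main} for the groups $C_G(g)$, this identifies the
linear forms $f$ with the families $z_V\in kC_G(V)$ satisfying (i)--(iii).

Moreover, $f(t(V,a))$ is the coefficient of the identity in $\Br_V(a)z_V$.
Multiplication by $b$ sends $t(V,a)$ to $t(V,ab)$, so its transpose sends
$(z_V)$ to $(\Br_V(b)z_V)$. The image of this transpose is the dual of
$T_i(\HH^*(B))$, as required. The last statement holds because derived
equivalences preserve the graded algebra $\HH^*(B)$.
\end{proof}

\section{Examples}\label{se:examples}

In this section we prove Theorem~\ref{th:false}. Let $V\ne1$ be an
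elementary abelian subgroup of $G$ of rank $i$, and suppose that
\begin{equation}\label{eq:isolated}
\text{every $p$-element of $G$ centralising a hyperplane of $V$ lies in $V$.}
\end{equation}
Then $V$ is maximal and has no adjacent subgroups. So $\{V\}$ is a closed
component, and $T_i(G)\ne0$ by Proposition~\ref{pr:independent}.

\begin{lemma}\label{le:semidirect}
Let $Q$ be elementary abelian of rank two, and let $A$ be a finite
$\bF_pQ$-module such that $C_A(v)=C_A(Q)$ for every non-identity element
$v$ of $Q$. Then $V=C_A(Q)\times Q$ satisfies \eqref{eq:isolated} in
$P=A\rtimes Q$. The $p$-rank of $P$ is the larger of the ranks of $A$
and $V$.
\end{lemma}

\begin{proof}
The group $Z=C_A(Q)$ is central in $P$ and has index $p^2$ in $V$. So a
hyperplane of $V$ contains an element $zv$ with $z\in Z$ and $1\ne v\in Q$.
The centraliser of this element is $C_A(v)Q=V$. For the last statement, an
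elementary abelian subgroup of $P$ which is not contained in $A$ meets $A$
in a subgroup of $Z$. Its rank is therefore at most that of $V$.
\end{proof}

\begin{eg}
Let $Q$ be a two dimensional $\bF_p$-subspace of $\bF_{p^3}$, acting on
$A=\bF_{p^3}\oplus\bF_{p^3}$ by
\[ v\cdot(a,z)=(a,\,z+av). \]
For $v\ne0$ we have $C_A(v)=0\oplus\bF_{p^3}$. So $P=A\rtimes Q$ has order
$p^8$, class two and $p$-rank six, while $V$ has rank five. Therefore
\[ H^{5,-5}_\fm H^*(P,k)\ne0. \]
This proves Theorem~\ref{th:false}\,(i). For $p=2$, the group $P$ has order
$256$, and has index two in a Sylow $2$-subgroup of $SL_3(8)$.
\end{eg}

\begin{eg}
Let $p$ be odd. The additive group $Q=\bF_{p^2}$ acts on
$A=\bF_p\oplus\bF_{p^2}\oplus\bF_{p^2}$ by
\[ v\cdot(s,a,z)=\bigl(s,\ a+sv,\ z+av+\tfrac12sv^2\bigr). \]
For $v\ne0$ we have $C_A(v)=0\oplus0\oplus\bF_{p^2}$. So $P=A\rtimes Q$ has
order $p^7$ and $p$-rank five, while $V$ has rank four. Thus
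$H^{4,-4}_\fm H^*(P,k)\ne0$, which proves Theorem~\ref{th:false}\,(ii).
\end{eg}

\begin{eg}
Let $q=p^f$ and $G=SL_m(q)$. The centre of $G$ has order prime to $p$, so
$G$ has the same cohomology as $PSL_m(q)$. Let $a$ satisfy $1\le a\le m/2$
and $q^a>p$. Choose a subspace $X$ of $\bF_q^m$ of dimension $a$, and set
$Y=\bF_q^m/X$. The elements of $G$ acting trivially on $X$ and $Y$ form an
elementary abelian group $V\cong\Hom_{\bF_q}(Y,X)$ of rank $fa(m-a)$. We
check \eqref{eq:isolated}.

Let $g$ be a $p$-element centralising a hyperplane $W$ of $V$. The maps
$Y\to X$ with image in a given proper subspace form a subgroup of index at
least $q^{m-a}>p$. So the images of the elements of $W$ span $X$, and $g$
stabilises $X$. Let $g_X$ and $g_Y$ be the unipotent maps which $g$ induces
on $X$ and $Y$.

A $g$-stable flag in $Y$ gives a filtration of $\Hom_{\bF_q}(Y,X)$ with
$m-a$ quotients isomorphic to $X$. So if $g_X\ne1$, then
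$|V:C_V(g)|\ge q^{m-a}>p$. Similarly, if $g_Y\ne1$, then a flag in $X$
gives $|V:C_V(g)|\ge q^a>p$. Both are impossible, and so $g\in V$.

We conclude that $T_i(G)\ne0$ for every $i=fa(m-a)$ with $1\le a\le m/2$
and $q^a>p$. The $p$-rank of $G$ is at least $f\lfloor m^2/4\rfloor$, which
exceeds $i$ if $a<\lfloor m/2\rfloor$. We may take $a=1$ if $m\ge4$ and
$f\ge2$, and $a=2$ if $m\ge6$. This proves Theorem~\ref{th:false}\,(iii).
It also shows that the number of cohomological degrees in which
Conjecture~\ref{conj} fails for a single group is unbounded.
\end{eg}

\section{Groups of small rank and symmetric groups}\label{se:positive}

Theorem~\ref{th:true} follows from Theorem~\ref{th:main} and the next two
propositions.

\begin{prop}
If $G$ has a closed component of rank $i\le3$, then $G$ has $p$-rank $i$.
\end{prop}

\begin{proof}
For $i=0$ this is clear, and for $i=1$ it is Lemma~\ref{le:closed} with
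$W=1$. Suppose that $i$ is two or three, and that the $p$-rank $r$ exceeds
$i$. Let $V$ belong to the component, and let $P$ be a Sylow $p$-subgroup
containing $V$. Since $r\ge3$, the group $P$ has a normal elementary
abelian subgroup $E$ of rank two \cite[Theorem~5.4.10]{Gorenstein}. We have
$|P:C_P(E)|\le p$, so some hyperplane $W$ of $V$ centralises $E$. If $E$ is
not contained in $V$, then $WE$ belongs to the component by
Lemma~\ref{le:closed}. So we may assume that $E\le V$.

Let $A\le P$ be elementary abelian of rank $r$, and set $A'=C_A(E)E$.
Either $A$ centralises $E$, or $C_A(E)$ has index $p$ in $A$ and does not
contain $E$. In both cases $A'$ is elementary abelian of rank $r$. If
$i=2$, then $V=E<A'$, contradicting the maximality of $V$. If $i=3$, then
$E$ is a hyperplane of $V$, so $A'$ has rank three by
Lemma~\ref{le:closed}. This contradicts $r>i$.
\end{proof}

\begin{prop}
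Every closed component of the symmetric group of degree $n$ has rank
$\lfloor n/p\rfloor$, which is the $p$-rank of this group.
\end{prop}

\begin{proof}
Choose a member $V$ of the component with as many orbits as possible. Being
maximal, $V$ is the direct product of the regular permutation groups which
it induces on its orbits. Suppose that one of these, say $V_1$, has rank at
least two. Write $V=V_1\times V_2$, where $V_2$ is the product of the other
factors.

A hyperplane $W_1$ of $V_1$ has $p$ non-trivial orbits. Let $E_1$ be the
direct product of the $p$ groups which $W_1$ induces on them. Then
$E_1\times V_2$ properly contains the hyperplane $W_1\times V_2$ of $V$. So
it belongs to the component by Lemma~\ref{le:closed}. It has more orbits
than $V$, which is a contradiction.

Thus all orbits of $V$ have length $1$ or $p$. By maximality, $V$ has fewer
than $p$ fixed points, and so its rank is $\lfloor n/p\rfloor$. Components
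of the largest rank are closed, so this number is the $p$-rank.
\end{proof}

\begin{remark}
For $p=2$, the least $2$-rank of a counterexample to Conjecture~\ref{conj}
is five or six. We have not determined which.
\end{remark}

\end{document}
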